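\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\hP}{\widehat P}
\newcommand{\hD}{\widehat D}

\title{Scheduling with Communication Delays\\ on a Fixed Number of Processors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that unit jobs with arbitrary precedence constraints and integer
communication delays of at most $c$ can be scheduled optimally on $m$
processors in time
\[
 2^{O(k^2)}\,n^{O(k)},\qquad k=m(c+1),
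\]
where $n$ is the number of jobs. In particular, the two-processor problem
with unit execution and unit communication times,
$P_2\mid\mathrm{prec},p_j=1,c=1\mid C_{\max}$, is solvable in polynomial
time. Its complexity had been open for three decades. The delays may depend
on the arc and on the pair of processors, task duplication may be allowed or
forbidden, and the objective may be the makespan or the total completion
time. The exponent must depend on $c$ unless $\mathrm{FPT}=\mathrm{W}[1]$:
we prove $\mathrm{W}[1]$-hardness in $c$ already for two processors.
\end{abstract}

\section{Problem and main theorems}\label{sec:intro}

An instance consists of a directed acyclic graph $G=(J,E)$ of $n$ unit jobs,
$m$ processors, and a delay $d_{xy}(\mu,\nu)\in\{0,\ldots,c\}$ for every arc
$xy$ and every ordered pair of processors $\mu,\nu$. An \emph{execution}
$(x,\mu,t)$ runs job $x$ on processor $\mu$ during $[t,t+1)$, where $t\ge0$.
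A \emph{schedule} is a finite set of executions, at least one per job, such
that executions on the same processor do not overlap and the following
holds. For every arc $xy$ and every execution $(y,\nu,t')$, some execution
$(x,\mu,t)$ satisfies
\begin{equation}\label{eq:supply}
 t+1+d_{xy}(\mu,\nu)\le t'.
\end{equation}
We then say that $(x,\mu,t)$ \emph{supplies} $(y,\nu,t')$. In the problem
\emph{without duplication}, every job has exactly one execution.

Let $\tau(x)$ be the earliest start time of $x$ and put $C_x=\tau(x)+1$. We
minimize either $C_{\max}=\max_xC_x$ or $\sum_xC_x$. Executions that end
after $C_{\max}$ can be deleted, so $C_{\max}$ is the usual makespan. The
delay is \emph{uniform} if $d_{xy}(\mu,\nu)$ is $0$ for $\mu=\nu$ and $c$
otherwise. Uniform delay one is known as the UET-UCT model. We write $L$ for
the input length.

\begin{theorem}[An exact algorithm for bounded delays]\label{thm:main}
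Put $k=m(c+1)$. With or without duplication, a schedule of minimum makespan,
or of minimum total completion time, can be computed deterministically with
\[
 O(L)+2^{O(k^2)}\,n^{138k}
\]
RAM operations. In particular, $P_m\mid\mathrm{prec},p_j=1,c=1\mid C_{\max}$
is solvable in polynomial time for every fixed $m$.
\end{theorem}

Proposition~\ref{prop:rational} extends the algorithm to rational delays.
The problem is $\mathrm{W}[2]$-hard in $m$ even for $c=0$~\cite{bf}. Our
second result shows that $c$ is not expected to leave the exponent either.

\begin{theorem}[Hardness in the delay]\label{thm:hard}
Makespan minimization on two processors with uniform delay $c$ is
$\mathrm{W}[1]$-hard in the parameter $c$, with or without duplication.
\end{theorem}

\paragraph{The central algorithmic idea.}
List the jobs of a schedule by their earliest start times. Two jobs that are
at least $k$ places apart in this list interact only through the precedence
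order. A block of $3k-2$ consecutive jobs, called a \emph{wall}, therefore
shields its two sides from each other. A dynamic program can join two
partial schedules along a common wall if it knows their job sets. There are
exponentially many such sets. We prove that some optimum schedule can be
assembled from pieces whose job sets are given by Boolean formulas with at
most $19$ atoms, each determined by one wall or one integer.

\paragraph{Previous results and status.}
Communication delays were studied by Rayward-Smith~\cite{rs} and by
Papadimitriou and Yannakakis~\cite{py}; see~\cite{vll,cp} for surveys. The
UET-UCT problem is NP-hard when $m$ is part of the input~\cite{rs}, even for
trees~\cite{lvv}. When $c$ is part of the input, two processors suffice for
NP-hardness~\cite{abfm}. The case of fixed $m\ge2$ and fixed $c\ge1$ has
remained unresolved. Its smallest instance, $m=2$ and $c=1$, is stated as
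open by Finta, Liu, Milis, and Bampis~\cite{flmb} in 1996 and by Quaddoura
and Samara~\cite{qs} in 2022.

\paragraph{Special precedence orders.}
In the UET-UCT model, polynomial algorithms were known for interval
orders~\cite{ae}, for orders of bounded width~\cite{verriet}, and for
forests on a fixed number of processors~\cite{vrkl}. On two processors they
were also known for series-parallel graphs~\cite{flmb} and graphs of depth
two~\cite{qs}.

\paragraph{Approximation algorithms.}
For fixed $m$ and bounded delays, Kulkarni, Li, Tarnawski, and Ye~\cite{klty}
obtained a $(1+\varepsilon)$-approximation of the makespan in time
$n^{(\log n)^{O((m^2/\varepsilon^2)\log\log n)}}$. Their result also covers
preemptive nonmigratory jobs of arbitrary length. For unit jobs,
Theorem~\ref{thm:main} replaces it by an exact polynomial algorithm.

\paragraph{Exact algorithms for general precedence orders.}
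With duplication and unlimited processors, a fixed delay can be handled in
polynomial time~\cite{jks}. Without delays, two processors are
classical~\cite{cg}, and Nederlof, Swennenhuis, and W\k{e}grzycki~\cite{nsw}
gave a subexponential algorithm for fixed $m$. The delay-free problem was
recently solved in polynomial time, for $m=3$ in an OpenAI
manuscript~\cite{openai} and for every fixed $m$ by Jansen~\cite{jansen}.

\paragraph{Relation to the delay-free algorithms and the new ideas.}
Our proof uses several devices from~\cite{openai,jansen}: lexicographic
normalization, separators found by a walk, splitting at a center and
reversing time, an invariant that forbids improving exchanges at a boundary,
and the enumeration of short formulas over cones and rank suffixes. We prove
everything in the form needed here.

The exchange argument of those papers is false in the presence of
communication delays. Moving a job \emph{earlier} can destroy feasibility,
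because the job may change its processor (Section~\ref{sec:example}). Only
distant jobs can be exchanged. Our structural result,
Theorem~\ref{thm:structure}, assumes nothing beyond this weaker property. It
is a statement about sets of linear extensions, which is why it covers
arbitrary networks, duplication, and both objectives at once. A second
difference is that we normalize once to find a center and again to subdivide
its sides. This removes the priority lists of~\cite{openai,jansen}, and the
number of atoms in a formula depends on neither $m$ nor $c$.

\section{Schedules as lists and a description language}\label{sec:lists}

\textbf{Road map.}
This section represents schedules by lists and defines the candidate job
sets. Section~\ref{sec:alg} gives the algorithm, and
Section~\ref{sec:example} gives two examples. Section~\ref{sec:correct}
derives correctness from the structural theorem, and Section~\ref{sec:time}
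bounds the running time. The structural theorem is proved in
Section~\ref{sec:structure} and Theorem~\ref{thm:hard} in
Section~\ref{sec:hard}.

Write $x\prec y$ if $G$ has a path of positive length from $x$ to $y$. The
words \emph{predecessor} and \emph{successor} refer to $\prec$. Put
\[
 r=k-1,\qquad w=3r+1,\qquad \ell=n-w+1.
\]
Note that $w\ge k\ge m$.

\subsection{Labels and fragments}

A \emph{listing} of a schedule is an ordering of $J$ by nondecreasing
$\tau$, with ties broken arbitrarily. By~\eqref{eq:supply}, every listing is
a linear extension of $\prec$. We write $\tau_i$ for the earliest start time
of the job at position $i$.

A \emph{label} is a nonempty set of pairs $(\mu,t)$ with integer times and
at most one pair per processor, whose earliest time $\tau$ lies in
$[0,(c+1)(n-1)]$ and whose other times are at most $\tau+c$. Without
duplication, a label consists of one pair. The number $\Lambda$ of labels
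satisfies
\[
 \Lambda\le(c+1)n\,(c+2)^m\le4^kn.
\]
A schedule is \emph{tidy} if the executions of each job form a label.

\begin{lemma}[Tidy schedules suffice]\label{lem:tidy}
Every schedule can be made tidy without increasing any $C_x$.
\end{lemma}
\begin{proof}
Round all start times down. Every constraint has the form $t+\delta\le t'$
with integer $\delta$ and is preserved. Keep only the first execution of a
job on each processor, since it supplies whatever the later ones supply.
Delete every execution of $x$ that starts after $\tau(x)+c$. Whatever it
supplied starts after $\tau(x)+c+1$ and is therefore supplied by an earliest
execution of $x$.

Take a listing and shift the schedule so that $\tau_1=0$. If
$\tau_{i+1}>\tau_i+c+1$, move all executions of the jobs after position $i$
earlier by a common amount, until equality holds. The executions of the
first $i$ jobs end by time $\tau_i+c+1$, and by then their results are
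available on every processor. The schedule thus remains feasible. In the end
$\tau_n\le(c+1)(n-1)$.
\end{proof}

An \emph{entry} is a job together with a label. A sequence of entries is
\emph{valid} if its earliest times are nondecreasing, its executions do not
overlap on any processor, and the supply condition holds for every arc with
both ends in the sequence.

\begin{definition}[Fragment]
A \emph{fragment} is a sequence of at least $w+1$ entries with distinct
jobs, such that no job precedes a job listed before it and every $w+1$
consecutive entries form a valid sequence.
\end{definition}

\begin{lemma}[Feasibility is local]\label{lem:local}
Let $n>w$. In every fragment,
\begin{equation}\label{eq:far}
 j-i>r\quad\Longrightarrow\quad\tau_j\ge\tau_i+c+1.
\end{equation}
The fragments containing all jobs are exactly the labelled listings of tidy
schedules.
\end{lemma}
\begin{proof}
Among $m+1\le w+1$ consecutive entries, two have earliest executions on the
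same processor. Hence $\tau_{i+m}\ge\tau_i+1$, which gives~\eqref{eq:far}
because $r+1=m(c+1)$.

A labelled listing of a tidy schedule is clearly a fragment. Conversely,
consider positions $i<j$ of a fragment. An arc between their jobs is
directed from $i$ to $j$. If $j-i\le w$, validity gives all constraints
between the two jobs. Otherwise~\eqref{eq:far} applies. All executions of
the first job then end by $\tau_j$, and its earliest execution supplies
every execution of the second.
\end{proof}

\subsection{Atoms and the candidate family}

For a set $Z$ of $w$ jobs, let $\hP_Z$ consist of $Z$ and all predecessors
of its members, and let $\hD_Z$ consist of $Z$ and all their successors. Put
$P_Z=\hP_Z\setminus Z$ and $D_Z=\hD_Z\setminus Z$. Fix one linear extension
of $\prec$, and call the position of a job in it the \emph{rank} of that
job. Let $R_h$ be the set of jobs of rank at least $h$. Thus $R_1=J$.

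\begin{definition}[The family $\cF$]
The \emph{atoms} are the sets $Z,P_Z,D_Z,\hP_Z,\hD_Z$ with $|Z|=w$ and the
sets $R_h$ with $1\le h\le n$. A subset of $J$ has \emph{length at most $K$}
if it is the value of a formula built from unions, intersections,
complements, and at most $K$ occurrences of atoms. The family $\cF$ consists
of the sets of length at most $19$.
\end{definition}

There are $O(n^w)$ atoms and, after complements are pushed to the atoms, a
constant number of formula shapes. Hence $|\cF|=O(n^{19w})$.

\section{The exact algorithm}\label{sec:alg}

Both objectives have the form $\sum_i\omega_i(\tau_i+1)$, with
$\omega=(0,\ldots,0,1)$ or $\omega=(1,\ldots,1)$.

\begin{definition}[State and realization]
A \emph{state} is a tuple $(a,b,A,B,W)$, where $1\le a<b\le\ell$, both $A$
and $B$ are sequences of $w$ entries, and $W\in\cF$. A \emph{realization} is
a fragment with positions numbered $a,\ldots,b+w-1$ that begins with $A$,
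ends with $B$, and has job set $W$. Its \emph{cost} is
$\sum_{i=a+w}^{b+w-1}\omega_i(\tau_i+1)$.
\end{definition}

The algorithm stores for each state the cheapest realization found so far,
if there is one.

\begin{algorithm}[Exact optimization]\label{alg:main}
\leavevmode
\begin{enumerate}
\item If $n\le w$, try all assignments of labels to jobs and return the best
schedule. Otherwise generate $\cF$ by evaluating all formulas.
\item For every $a<\ell$ and every fragment of $w+1$ entries whose job set
$W$ belongs to $\cF$, store the fragment at the state $(a,a+1,A,B,W)$ that
it realizes.
\item Process the pairs $a<b$ by increasing $b-a$. For every $z$ with
$a<z<b$, consider all pairs of states $(a,z,A,M,W_1)$ and $(z,b,M,B,W_2)$
with stored realizations. Test whether
\begin{enumerate}[label=(\roman*)]
\item $W_1\cap W_2$ is the set of jobs in $M$;
\item no job of $W_2\setminus W_1$ precedes a job of $W_1\setminus W_2$;
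\item $W_1\cup W_2\in\cF$.
\end{enumerate}
If so, join the two realizations by identifying their copies of $M$. Store
the result at $(a,b,A,B,W_1\cup W_2)$ unless a realization of no larger cost
is already there.
\item Among the realizations stored at the states $(1,\ell,A,B,J)$, return
one with the smallest objective value.
\end{enumerate}
\end{algorithm}

\section{Two small examples}\label{sec:example}

\paragraph{Labels record duplication.}
Take two processors, uniform delay one, and jobs $u,x,y$ with arcs $ux$ and
$uy$. Without duplication the optimum makespan is three. The entries
\[
 (u,\{(1,0),(2,0)\}),\qquad(x,\{(1,1)\}),\qquad(y,\{(2,1)\})
\]
describe a schedule of makespan two. Job $u$ is executed twice but occupies
one position of the listing.

\paragraph{Nearby jobs cannot be exchanged.}
Now take uniform delay two and jobs $x,y,v$ with the single arc $xv$. Run
$y$ on processor~1 at time~0, and run $x,v$ on processor~2 at times $1,2$.
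Job $x$ has no predecessor and $y$ has no successor, so without delays they
could trade places. Here the trade puts $x$ on processor~1, and its result
reaches processor~2 only at time~3. This explains the condition $j-i>r$ in
Definition~\ref{def:exchange}.

\section{Correctness}\label{sec:correct}

For $n\le w$, correctness follows from Lemma~\ref{lem:tidy}. From now on
assume $n>w$.

\subsection{Soundness}

\begin{lemma}[Stored sequences are realizations]\label{lem:sound}
Every sequence stored at a state realizes that state. The cost of a join is
the sum of the costs of its two parts.
\end{lemma}
\begin{proof}
Consider a join of two realizations. Its jobs are distinct by~(i). Two
entries that do not lie in a common part consist of a job of
$W_1\setminus W_2$ followed by a job of $W_2\setminus W_1$, and~(ii) covers
this case. The parts overlap in $w$ entries, so any $w+1$ consecutive
entries lie in one part and are valid. The two costs are sums over the
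positions $[a+w,z+w)$ and $[z+w,b+w)$.
\end{proof}

\subsection{Exchanging distant jobs}

We regard a linear extension as a map $\sigma$ from positions to jobs, and
write $\sigma[i,j)$ for the set of jobs at positions $i,\ldots,j-1$.

\begin{definition}[Exchangeable set]\label{def:exchange}
A set $\cS$ of linear extensions of $\prec$ is \emph{exchangeable} if the
following holds for all $\sigma\in\cS$ and all positions $i,j$ with $j-i>r$.
If every predecessor of $\sigma(j)$ has position less than $i-r$, and every
successor of $\sigma(i)$ has position greater than $j+r$, then swapping
$\sigma(i)$ and $\sigma(j)$ gives a member of $\cS$.
\end{definition}

\begin{lemma}[Optimum listings are exchangeable]\label{lem:exchange}
The listings of the optimum tidy schedules form a nonempty exchangeable set.
\end{lemma}
\begin{proof}
The set is nonempty by Lemma~\ref{lem:tidy}. Let $\sigma,i,j$ be as in the
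definition, and put $y=\sigma(i)$ and $x=\sigma(j)$. These two jobs are
incomparable. Choose earliest executions $(y,\mu,\tau_i)$ and
$(x,\nu,\tau_j)$. Delete all executions of $x$ and $y$, and insert
$(x,\mu,\tau_i)$ and $(y,\nu,\tau_j)$. No overlap arises. We check the four
kinds of affected arcs using~\eqref{eq:far}.
\begin{itemize}
\item A predecessor of $x$ has position less than $i-r$. Its earliest
execution starts by $\tau_i-c-1$.
\item A successor of $x$ has position greater than $j$. All its executions
start at or after $\tau_j\ge\tau_i+c+1$.
\item A predecessor of $y$ has position less than $i$. Its earliest
execution starts by $\tau_i\le\tau_j-c-1$.
\item A successor of $y$ has position greater than $j+r$. All its executions
start at or after $\tau_j+c+1$.
\end{itemize}
In each case~\eqref{eq:supply} holds regardless of the processors. The new
schedule is tidy and has the same sequence $\tau_1,\ldots,\tau_n$. It is
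therefore optimum, and the swapped order is one of its listings.
\end{proof}

\subsection{Why an optimum schedule is found}

A \emph{segment} is a pair $(a,b)$ with $1\le a<b\le\ell$. It is
\emph{decomposable} in $\sigma$ if $\sigma[a,b+w)\in\cF$ and either $b=a+1$,
or there is $z$ with $a<z<b$ such that $(a,z)$ and $(z,b)$ are decomposable.
This property depends only on the positions $[a,b+w)$ of $\sigma$.

\begin{theorem}[A decomposition with short descriptions]\label{thm:structure}
Every nonempty exchangeable set contains a linear extension in which
$(1,\ell)$ is decomposable.
\end{theorem}

The proof is given in Section~\ref{sec:structure}.

\begin{theorem}[Correctness of the algorithm]\label{thm:correct}
Algorithm~\ref{alg:main} returns an optimum schedule.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:local} and~\ref{lem:sound}, every candidate in Step~4 is
a schedule. By Lemma~\ref{lem:exchange} and Theorem~\ref{thm:structure},
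some optimum tidy schedule has a listing in which $(1,\ell)$ is
decomposable. For each decomposable segment $(a,b)$, the entries of this
listing at positions $[a,b+w)$ realize a state. We claim that the algorithm
stores a realization of no larger cost at that state.

For $b=a+1$ this happens in Step~2. Otherwise the claim holds for $(a,z)$
and $(z,b)$ by induction. Their states pass the tests (i)--(iii), which
depend only on the states and not on the stored realizations. Costs add,
which proves the claim. Finally, the objective value of a realization of
$(1,\ell,A,B,J)$ is its cost plus a term determined by $A$.
\end{proof}

\section{Running-time analysis}\label{sec:time}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness is Theorem~\ref{thm:correct}. For $n\le w$, Step~1 tries
$\Lambda^n=2^{O(k^2)}$ assignments. For $n>w$, the number of states is at
most
\[
 S=n^2(n\Lambda)^{2w}\cdot O(n^{19w})=2^{O(k^2)}n^{23w+2}.
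\]
Steps~1 and~2 enumerate $O(S)$ formulas and sequences, and Step~3 examines
at most $S^2$ pairs. Keep $\cF$ and the states in binary tries. Since
$m,c<n$, each formula evaluation, validity test, join, and lookup takes
$O(n^4)$ operations. The total is $2^{O(k^2)}n^{46w+8}$, and
$46w+8\le138k$.
\end{proof}

\begin{proposition}[Rational delays]\label{prop:rational}
Fix integers $m$ and $c$, and allow rational delays in $[0,c]$. With or
without duplication, both objectives admit a fully polynomial-time
approximation scheme. If the delays take a fixed number $s$ of distinct
values, an optimum schedule can be found in polynomial time.
\end{proposition}
\begin{proof}
Integrality served only to bound the number of labels. Suppose that some
optimum schedule takes all its start times from a known finite set $\cT$.
Define labels as before, but with times in $\cT$. The two deletion steps of
Lemma~\ref{lem:tidy} and all later proofs remain valid, now with
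$\Lambda\le(|\cT|+1)^m$.

Suppose that there are $s$ delay values. Take a schedule with at most one
execution per job and processor. Fix the order on each processor and the
suppliers of each execution, and start everything as early as possible.
Every start time becomes a sum of at most $mn$ terms of the form $1$ or
$1+d$, where $d$ is a delay value. These sums form a suitable set with
$|\cT|\le(mn+1)^{s+1}$.

In general, put $q=\lceil1/\varepsilon\rceil$ and round the delays up to
multiples of $1/q$. A schedule for the rounded instance is feasible for the
original one. Conversely, multiplying the start times of an original
schedule by $1+1/q$ makes it feasible for the rounded instance, since
$(1+1/q)(1+d)\ge1+d+1/q$. The optimum thus grows by a factor of at most
$1+\varepsilon$. The proof of Lemma~\ref{lem:tidy}, with rounding to
multiples of $1/q$, gives a set $\cT$ of size at most $q(c+1)n$ for the
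rounded instance.
\end{proof}

\section{Structural induction and short descriptions}\label{sec:structure}

Fix a nonempty exchangeable set $\cS$. We modify one of its members
recursively, and each modification stays within $\cS$. This is an existence
argument, and the algorithm performs none of these steps.

\paragraph{How the proof is organized.}
We describe the jobs inside a segment by two sets. One excludes everything
to their left, and the other excludes everything to their right. Splitting
at a suitable wall produces such sets for the two parts, at the price of a
few more atoms. We prevent these atoms from accumulating by using two kinds
of split. One kind produces sets that do not refer to earlier splits at all.
The other kind reuses one fixed set and changes only a wall and a rank
threshold.

\subsection{Walls, certificates, and separators}

Let $\sigma\in\cS$. For $1\le t\le\ell$, \emph{wall} $t$ consists of the
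positions $[t,t+w)$. Put $Z_t=\sigma[t,t+w)$, and write $P_t$ for $P_{Z_t}$,
and similarly for the other atoms. Since $\sigma$ is a linear extension,
\begin{equation}\label{eq:cones}
 P_t=\hP_t\cap\sigma[1,t),\quad \hP_t\subseteq\sigma[1,t+w),\quad
 D_t\subseteq\sigma[t+w,n],\quad \hD_t\subseteq\sigma[t,n].
\end{equation}

The \emph{interior} of a segment $(a,b)$ is $I(a,b)=\sigma[a+w,b)$. It is
empty if $b\le a+w$. A \emph{left certificate} $Y$ and a \emph{right
certificate} $X$ of $(a,b)$ are sets with
\[
 I(a,b)\subseteq Y\subseteq\sigma[a+w,n],\qquad
 I(a,b)\subseteq X\subseteq\sigma[1,b).
\]
For any such pair,
\begin{equation}\label{eq:whole}
 \sigma[a,b+w)=Z_a\cup(X\cap Y)\cup Z_b.
\end{equation}
The segment is \emph{covered} if $I(a,b)\subseteq D_a\cup P_b$. A
\emph{rearrangement} of $(a,b)$ is a member of $\cS$ that agrees with
$\sigma$ outside $[a+w,b)$. It preserves the two walls, the interior as a
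set, the certificates, and the property of being covered.

\begin{definition}[Separator]
Let $F$ be an interval of positions and $H\subseteq J$. Wall $t$
\emph{separates $H$ on $F$} if both of the following hold.
\begin{description}
\item[(High)] Every job of $\sigma(F)\setminus H$ at a position less than
$t+r$ has a successor at a position in $[t+r,t+w)$.
\item[(Low)] Every job of $\sigma(F)\cap H$ at a position at least $t+w$
belongs to $D_t$.
\end{description}
\end{definition}

By (High), every job of $\sigma(F)\setminus H$ at a position less than $t$
belongs to $P_t$. A separator on $F$ is also a separator on every
subinterval of $F$.

\begin{lemma}[Certificates from a separator]\label{lem:cert}
Let $a\le t<b$, let wall $t$ separate $H$ on $[a+w,b)$, and put $I=I(a,b)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $a<t$, $X'\subseteq\sigma[1,b)$, and $X'\cap I=I\cap H$, then
$P_t\cup(X'\setminus\hD_t)$ is a right certificate of $(a,t)$.
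\item If $Y'\subseteq\sigma[a+w,n]$ and $Y'\cap I=I\setminus H$, then
$D_t\cup(Y'\setminus\hP_t)$ is a left certificate of $(t,b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use~\eqref{eq:cones} throughout.

(a) A job of $I(a,t)\setminus H$ lies in $P_t$ by (High). A job of
$I(a,t)\cap H$ lies in $X'$ and not in $\hD_t$. Now take a job of $X'$ at a
position at least $t$. Either it lies in $Z_t$, or its position is in
$[t+w,b)$. In the second case it belongs to $X'\cap I\subseteq H$, and hence
to $D_t$ by (Low). In both cases it is removed with $\hD_t$.

(b) A job of $I(t,b)\cap H$ lies in $D_t$ by (Low). A job of
$I(t,b)\setminus H$ lies in $Y'$ and not in $\hP_t$. Now take a job of $Y'$
at a position less than $t+w$. Either it lies in $Z_t$, or its position is
in $[a+w,t)$. In the second case it belongs to $Y'\cap I=I\setminus H$, and
hence to $P_t$ by (High). In both cases it is removed with $\hP_t$.
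\end{proof}

\subsection{Finding separators by distant exchanges}

A \emph{priority order} $\lhd$ is a linear extension of $\prec$. We call
$\sigma\in\cS$ \emph{normalized on $F$ for $\lhd$} if it is
lexicographically smallest, with jobs compared by $\lhd$, among the members
of $\cS$ that agree with it outside $F$. Every member of $\cS$ can be
normalized by changing only positions in $F$.

\begin{lemma}[Advancing a wall]\label{lem:walk}
Let $\sigma$ be normalized on $F=[f,b)$ for $\lhd$, where $b\le\ell$, and
let $H$ be an initial segment of $\lhd$. Let wall $t<b$ satisfy $t+w\ge f$
and \textup{(High)} for $H$ on $F$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $x=\sigma(j)$ with $t+w\le j<b$. Suppose that all predecessors of
$x$ have positions less than $t$, and that $x\lhd y$ for all
$y\notin H\cup\{x\}$. Then $t'=j-2r$ satisfies $t<t'<b$ and \textup{(High)}.
\item Some wall $z$ with $t\le z<b$ separates $H$ on $F$.
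\end{enumerate}
\end{lemma}
\noindent\emph{Proof idea.}
A job outside $H$ that lies well before $x$ would trade places with $x$,
unless one of its successors is in the way. Following such successors leads
to a position within distance $r$ of $x$.
\begin{proof}
(a) We have $t+r+1\le t'\le j<b$ and $[t'+r,t'+w)=[j-r,j+r]$. Let
$y=\sigma(i)\notin H$ with $i\in F$ and $i<j-r$. We need a successor of $y$
at a position in $[j-r,j+r]$. No successor of $y$ lies in $H$, because $H$
is an initial segment of a linear extension.

First let $i\ge t+r$. Then $j-i>r$, and all predecessors of $x$ have
positions less than $t\le i-r$. If all successors of $y$ had positions
greater than $j+r$, swapping $x$ and $y$ would give a member of $\cS$. It
would agree with $\sigma$ outside $F$ and be lexicographically smaller,
since $x\lhd y$. Hence $y$ has a successor at a position in $(i,j+r]$. If
this position is less than $j-r$, it lies in $F$, and we repeat the argument
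for that successor. Positions increase, so we eventually reach $[j-r,j+r]$.

Now let $i<t+r$. By (High) for $t$, job $y$ has a successor at a position
$i'\in[t+r,t+w)$. Since $i<i'<j$, we have $i'\in F$. Either $i'\ge j-r$, or
the first case applies to this successor.

(b) If (Low) holds, take $z=t$. Otherwise let $j\in[t+w,b)$ be the first
position with $x=\sigma(j)\in H\setminus D_t$. No predecessor of $x$ lies in
$Z_t$. A predecessor at a position in $[t+w,j)$ would lie in $H$, hence in
$D_t$ by the choice of $j$, and this would put $x$ in $D_t$. Thus (a)
applies. Replace $t$ by $t'$ and repeat. The process stops because $t$
increases and stays below $b$.
\end{proof}

\subsection{The information maintained at a segment}

Put $H_h=J\setminus R_h$, the set of jobs of rank less than $h$.

\begin{definition}[Anchor and node]\label{def:node}
An \emph{anchor} of the segment $(a,b)$ in $\sigma$ is a triple $(e,Y,h)$,
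with $1\le e\le a$ and $1\le h\le n$, that satisfies the following for
$F=[e+w,b)$.
\begin{description}
\item[(A1)] $Y$ is a left certificate of $(e,b)$ of length at most $7$.
\item[(A2)] Wall $a$ separates $H_h$ on $F$.
\item[(A3)] No member of $\cS$ that agrees with $\sigma$ outside $F$ is
lexicographically smaller than $\sigma$, by rank, on the positions
$[1,a+w)$.
\end{description}
The segment is a \emph{forward node} if it has an anchor and a right
certificate $X$ such that either $X$ has length at most $4$, or the segment
is covered and $X$ has length at most $7$.
\end{definition}

If $Y$ is a left certificate of $(a,b)$ of length at most $7$, then
$(a,Y,1)$ is an anchor. Indeed, $H_1$ is empty and $F$ has no position less
than $a+w$, so (A2) and (A3) are immediate. We call this a \emph{fresh}
anchor.

\paragraph{Reversal.}
Reverse the order $\prec$, the rank order, and every member of $\cS$.
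Definition~\ref{def:exchange} is symmetric, so the reversed set is
exchangeable. Wall $t$ becomes wall $\ell+1-t$. The atoms $P_Z,\hP_Z$ trade
roles with $D_Z,\hD_Z$, and each $R_h$ with $h>1$ becomes the complement of
such an atom. Lengths, the family $\cF$, and decomposability are therefore
unchanged, while left and right certificates trade roles. A \emph{backward
node} is a segment that becomes a forward node under reversal. A \emph{node}
is a forward or backward node. Only linear extensions are reversed here, so
we need no symmetry of the scheduling model.

\begin{lemma}[Nodes have short descriptions]\label{lem:short}
If $(a,b)$ is a node, then $\sigma[a,b+w)\in\cF$.
\end{lemma}
\begin{proof}
By reversal, assume that it is a forward node. Apply Lemma~\ref{lem:cert}(b)
to the segment $(e,b)$ with $t=a$, $H=H_h$, and $Y'=Y\cap R_h$. It shows
that
\[
 D_a\cup\bigl((Y\cap R_h)\setminus\hP_a\bigr)
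\]
is a left certificate of $(a,b)$. Its length is at most $10$.
Formula~\eqref{eq:whole} therefore uses at most $10+7+2=19$ atoms.
\end{proof}

\begin{lemma}[Anchors persist]\label{lem:persist}
Let $(e,Y,h)$ be an anchor of $(a,b)$ in $\sigma$, let $\sigma'$ be a
rearrangement of $(a,b)$, and let $a<z\le b$. Then $(e,Y,h)$ is an anchor of
$(a,z)$ in $\sigma'$.
\end{lemma}
\begin{proof}
We have $\sigma'[e+w,z)\subseteq\sigma[e+w,b)$ and
$\sigma'[e+w,n]=\sigma[e+w,n]$, which gives (A1). Condition (High) concerns
only positions less than $a+w$, and these are unchanged. Condition (Low)
follows from $\sigma'[a+w,z)\subseteq\sigma[a+w,b)$. For (A3), a member of
$\cS$ that agrees with $\sigma'$ outside $[e+w,z)$ also agrees with $\sigma$
outside $[e+w,b)$. Moreover, $\sigma$ and $\sigma'$ coincide on $[1,a+w)$.
\end{proof}

\subsection{The construction at one node}

\begin{lemma}[Splitting a node]\label{lem:split}
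Let $(a,b)$ be a forward node with $b\ge a+2$. There are a rearrangement of
$(a,b)$ and a wall $z$ with $a<z<b$ such that, after the rearrangement,
$(a,z)$ is a forward node and $(z,b)$ is a node.
\end{lemma}
\begin{proof}
Let $(e,Y,h)$ be the anchor and $X$ the right certificate. By
Lemma~\ref{lem:persist}, the segment $(a,z)$ will have an anchor whichever
rearrangement and wall we choose. The set $X$ will be a right certificate of
$(z,b)$.

\medskip\noindent\textbf{Case 1: the segment is covered.}
By~\eqref{eq:cones}, the set $P_b$ is closed under taking predecessors.
Choose a priority order in which it is an initial segment, and normalize on
$[a+w,b)$. Wall $a+1$ satisfies (High) vacuously, since $a+1+r\le a+w$. By
Lemma~\ref{lem:walk}(b), some wall $z$ with $a<z<b$ separates $P_b$ on
$[a+w,b)$.

Apply Lemma~\ref{lem:cert} with $H=X'=P_b$ and $Y'=D_a\setminus P_b$. The
hypothesis on $Y'$ holds because the segment is covered. We obtain
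\[
 P_z\cup(P_b\setminus\hD_z)
 \qquad\text{and}\qquad
 D_z\cup\bigl((D_a\setminus P_b)\setminus\hP_z\bigr).
\]
The first set is a right certificate of $(a,z)$ of length at most $3$, so
$(a,z)$ is a forward node. The second is a left certificate of $(z,b)$ of
length at most $4$. Under reversal it becomes a right certificate, and $X$
becomes a left certificate of length at most $7$, which gives a fresh
anchor. Hence $(z,b)$ is a backward node.

\medskip\noindent\textbf{Case 2: the segment is not covered.}
Then $X$ has length at most $4$. Normalize on $F=[e+w,b)$ for the rank
order. By (A3), no position less than $a+w$ changes. The result is thus a
rearrangement of $(a,b)$, and $(e,Y,h)$ is still an anchor.

Since the segment is not covered, $I(a,b)\setminus D_a$ is nonempty. Let $x$
be its job of smallest rank, and let $g$ be that rank. Condition (Low) in
(A2) gives $g\ge h$. Wall $a$ separates $H_g$ on $F$: condition (High) holds
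because $H_g\supseteq H_h$, and (Low) holds by the choice of $x$.

No predecessor of $x$ lies in $Z_a$. A predecessor in $I(a,b)$ would have
smaller rank, would therefore lie in $D_a$, and would put $x$ in $D_a$. So
all predecessors of $x$ have positions less than $a$. Also, $x$ has the
smallest rank outside $H_g$. Apply Lemma~\ref{lem:walk}(a) to $x$ with $t=a$
and $H=H_g$, and then apply part~(b) to the resulting wall. This gives a
wall $z$ with $a<z<b$ that separates $H_g$ on $F$.

The triple $(e,Y,g)$ is an anchor of $(z,b)$. Condition (A1) is unchanged,
(A2) has just been shown, and (A3) follows from normalization on $F$.
Together with $X$, it makes $(z,b)$ a forward node.

Both $a$ and $z$ separate $H_g$. A job of $I(a,z)$ therefore lies in $D_a$
if it belongs to $H_g$, and in $P_z$ otherwise. Thus $(a,z)$ is covered. By
Lemma~\ref{lem:cert}(a) with $X'=X\setminus R_g$, it has the right
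certificate
\[
 P_z\cup\bigl((X\setminus R_g)\setminus\hD_z\bigr),
\]
of length at most $4+3=7$. Hence $(a,z)$ is a forward node.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
We show by induction on $b-a$ that every node $(a,b)$ has a rearrangement in
which it is decomposable. By reversal it suffices to treat forward nodes.
Lemma~\ref{lem:short} gives $\sigma[a,b+w)\in\cF$, and no rearrangement of
$(a,b)$ changes this set. This settles the case $b=a+1$.

For $b\ge a+2$, apply Lemma~\ref{lem:split}. By induction, first rearrange
$(z,b)$ so that it is decomposable. This changes only positions in
$[z+w,b)$. The right certificate of $(a,z)$ is unaffected, and so is the
property of being covered. All changes so far form one rearrangement of
$(a,b)$, so $(a,z)$ still has an anchor by Lemma~\ref{lem:persist}. It is
therefore still a forward node. By induction, rearrange it so that it is
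decomposable. This changes only positions less than $z$, so $(z,b)$ remains
decomposable. Hence $(a,b)$ is decomposable.

Finally, take any $\sigma\in\cS$. The segment $(1,\ell)$ has the left
certificate $J\setminus Z_1$ and the right certificate $J\setminus Z_\ell$,
each of length at most one. With a fresh anchor it is a forward node, and
the theorem follows.
\end{proof}

\section{Hardness in the delay}\label{sec:hard}

We use the following theorem of Lin~\cite{lin}. Let $\kappa\equiv5\pmod6$
and $s=\binom\kappa2$. Given a graph with $N$ vertices, where $N$ exceeds a
computable function of $\kappa$, one can construct in polynomial time a
bipartite graph with sides $A,B$ and two properties. If the given graph has
a $\kappa$-clique, then some $s$ vertices of $A$ have at least
$N^{6/(\kappa+1)}$ common neighbors. If it has none, then any $s$ vertices
of $A$ have at most $(\kappa+1)!$ common neighbors.

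\begin{proof}[Proof of Theorem~\ref{thm:hard}]
A \emph{staircase} in a bipartite graph consists of distinct vertices
$a_1,\ldots,a_c$ on the first side and $b_1,\ldots,b_c$ on the second, such
that $a_ib_j$ is an edge whenever $i+j\le c+1$.

\medskip\noindent\textbf{Step 1: from cliques to staircases.}
Start with an instance of $\kappa$-\textsc{Clique}. Add universal vertices
and increase $\kappa$ accordingly, so that $\kappa\equiv5\pmod6$. Put
$\theta=(\kappa+1)!+1$ and $c=s\theta$. Add isolated vertices until Lin's
theorem applies and $N^{6/(\kappa+1)}\ge c$. In the resulting bipartite
graph, replace every vertex of $A$ by $\theta$ copies. Then add isolated
vertices until both sides, now called $A'$ and $B'$, have the same size
$g>c$.

If there is a $\kappa$-clique, then $c=s\theta$ vertices of $A'$ have $c$
common neighbors, and these form a staircase. Conversely, in a staircase the
vertices $a_1,\ldots,a_{(s-1)\theta+1}$ are all adjacent to
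$b_1,\ldots,b_\theta$. They include copies of $s$ distinct vertices of $A$.
Since $\theta>(\kappa+1)!$, there is a $\kappa$-clique.

\medskip\noindent\textbf{Step 2: the scheduling instance.}
The jobs are $A'\cup B'$ and two chains $u_1,\ldots,u_g$ and
$v_1,\ldots,v_g$. Add the arc $u_{g-c}v_1$, the arcs $av_1$ for $a\in A'$,
and the arcs $u_gb$ for $b\in B'$. Add the arc $ab$ for every
\emph{nonadjacent} pair $a\in A'$, $b\in B'$. We claim that makespan $2g$ is
achievable exactly when there is a staircase.

Suppose that processor~1 runs $A'$ and then the $v$-chain, while processor~2
runs the $u$-chain and then $B'$, without idle time. The arc $u_{g-c}v_1$ is
satisfied, and the only other arcs between the processors lead from $A'$ to
$B'$. Let $a_i$ be the $i$th job of $A'$ counted from the end, and let $b_j$
be the $j$th job of $B'$. The time between these two jobs is $i+j-2$, which
is less than $c$ exactly when $i+j\le c+1$. Hence a schedule of this form is
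feasible exactly when $a_1,\ldots,a_c,b_1,\ldots,b_c$ is a staircase.

\medskip\noindent\textbf{Step 3: every schedule of makespan $2g$ has this
form.}
There are $4g$ jobs. Within $[0,2g)$ there is therefore no idle time and no
duplication, and all start times are integers. The chains force $A'$ to
finish by time $g$ and $B'$ to start no earlier than $g$.

Suppose that $v_1$ starts before time $g$. Then the slot $[g-1,g)$ contains
no job of $A'\cup B'$, so it contains one job from each chain. Both are
successors of $u_{g-c}$, which ends before $v_1$ starts. One of them runs on
a different processor from $u_{g-c}$. A path leading to it incurs a delay,
so it starts no earlier than $(g-c)+c=g$, a contradiction.

Thus $A'$ and the $u$-chain fill $[0,g)$, while $B'$ and the $v$-chain fill
$[g,2g)$. Each chain runs without a break and so stays on one processor. Say
that the $u$-chain uses processor~2. Then $A'$ uses processor~1. So does
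$v_1$, because it starts immediately after the last job of $A'$. Hence $B'$
uses processor~2.

Since $c$ depends only on $\kappa$, this is a parameterized reduction from
\textsc{Clique}.
\end{proof}

\section{Summary and open problems}

Unit-job scheduling with integer communication delays is solvable in
polynomial time once the number of processors and the largest delay are both
fixed. This holds for arbitrary precedence orders, with or without
duplication. Unless $\mathrm{FPT}=\mathrm{W}[1]$, neither parameter can be
removed from the exponent.

\paragraph{Open problems.}
We have not optimized the exponent, and the algorithm is far from practical.
Does the two-processor UET-UCT problem have an algorithm of small degree?
Must the exponent grow linearly with the product $mc$? Finally, can the
approximation scheme of Proposition~\ref{prop:rational} be replaced by an
exact polynomial algorithm when every arc has its own rational delay?

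\end{document}
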